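\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathsf{E}\,}
\newcommand{\rb}{\bar{\rho}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}

\title{Optimal Regret for Portfolios and Quantum States \\ in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider online learning with the logarithmic loss, where the decisions are portfolios, real density matrices, or quantum states. Let $n$ be the dimension of the decision set and $T$ the number of rounds. We give a randomized algorithm that, on every fixed sequence of losses and with high probability, has the optimal regret $O(n \log T)$ and runs in total time $\tilde{O}(nT + n^3)$. No bound on the gradients is assumed. For $T \geq n^2$ the running time is nearly linear in the size of the input, so the regret rate of Cover's universal portfolio is available at essentially the cost of the exponentiated gradient method. Against adaptive adversaries, we obtain the same regret in time $\tilde{O}(nT + n^4)$. The proof compresses the curvature of many losses into a single randomly signed sum of gradients.
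\end{abstract}

\section{Introduction}

Consider the following game. Let $\V$ be the space of $d \times d$ Hermitian matrices, $d \geq 2$, and let
\[
\D := \{ \rho \in \V \mid \rho \geq 0, \ \tr \rho = 1 \} .
\]
In round $t = 1, \ldots, T$, a learner announces $\rho_t \in \D$ and then observes a non-zero positive semi-definite $A_t \in \V$. Its regret is
\begin{equation}
\Reg_T := \max_{\rho \in \D} \sum_{t=1}^T \log \tr ( A_t \rho ) - \sum_{t=1}^T \log \tr ( A_t \rho_t ) . \tag{R} \label{eq_regret}
\end{equation}
Write $n$ for the dimension of $\D$; here $n = d^2 - 1$. We treat two other choices of $\V$ at the same time.
\begin{itemize}
\item For real diagonal matrices, $\D$ is the probability simplex, $n = d - 1$, and the game is online portfolio selection \cite{Cover1991}.
\item For real symmetric matrices, $\D$ is the spectrahedron and $n = d(d+1)/2 - 1$.
\end{itemize}

Our learner is Algorithm~\ref{alg_main}. It keeps a \emph{model}, defined in Section~\ref{sec_model}, which provides a center $\rb \in \D$, a positive definite operator $H$ on the traceless subspace $\V_0 \subset \V$, and a counter $N$. The rounds are grouped into \emph{phases}, during which the model is frozen. The phases are grouped into \emph{epochs}, between which the model is re-initialized. At the start of a phase, the learner draws independent Gaussian vectors $\xi_1, \ldots, \xi_k \sim \mathcal{N}(0, H^{-1})$ in $\V_0$. They define a \emph{sketch} $S : \V \to \mathbb{R}^k$ and its adjoint:
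\[
S B := k^{-1/2} \big( \tr ( B \xi_i ) \big)_{1 \leq i \leq k} , \qquad S^* \gamma = k^{-1/2} \sum_{i=1}^k \gamma_i \xi_i .
\]
Given a failure probability $\delta \in (0,1)$, we set
\[
L := \log \frac{dT}{\delta} , \quad \theta := 2^{-16} , \quad \eta := \theta^2 , \quad k := \lceil C_0 L \rceil , \quad M := C_0 n L^2 ,
\]
where $C_0 \geq 1$ is a large absolute constant. If $T \leq C_0 n$, the learner simply announces $I/d$ in every round.

\begin{algorithm}[t]
\caption{Sketched Learner for the Logarithmic Loss}
\label{alg_main}
\begin{algorithmic}[1]
\State $e \leftarrow 0$; initialize the model; $G, Y \leftarrow 0$; draw $S$
\For{$t = 1, \ldots, T$}
\State announce $\rho_t := \rb + 16 S^* S G$ and observe $A_t$
\If{a coin with success probability $2^{-e}$ succeeds} \Comment{round $t$ is \emph{used}}
\State $B_t := A_t / \tr ( A_t \rb )$; draw a uniform sign $\epsilon_t \in \{ -1, 1 \}$
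\State $G \leftarrow G + \eta B_t$; \ $Y \leftarrow Y + ( \eta / 16 ) \epsilon_t B_t$
\EndIf
\If{$\max \{ \norm{SG}_2, \norm{SY}_2 \} \geq \theta$ or $t = T$} \Comment{the phase ends}
\State \textsc{Update}$(G, Y)$ \Comment{Algorithm~\ref{alg_update}}
\If{$N \geq M$} \Comment{the epoch ends}
\State $e \leftarrow e + 1$; initialize the model
\EndIf
\State $G, Y \leftarrow 0$; draw a new $S$
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Motivation and Related Work}

The appeal of the exponentiated gradient (EG) method is its cost: one step takes $O(d)$ operations on the simplex and one eigendecomposition for matrices. Li and Cevher \cite{Li2017} pointed out that the logarithmic loss of quantum state tomography and portfolio selection violates the Lipschitz and smoothness conditions under which EG had been analyzed. They proved an asymptotic guarantee for EG with Armijo line search. Their work leads to a quantitative question. Can a method this cheap attain the best possible rate for the logarithmic loss?

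For the game \eqref{eq_regret}, the trade-off between regret and computation has been studied since Cover's paper; see \cite{Erven2020,Li2026}. The minimax regret on the simplex is $( n/2 + o(1) ) \log T$ as $T \to \infty$ \cite{Ordentlich1998}. Table~\ref{tab} lists the main published algorithms. Those with linear cost per round have regret bounds of order $\sqrt{T}$, and those with polylogarithmic regret cost at least $d^2$ per round. J\'ez\'equel, Ostrovskii, and Gaillard \cite[Section~1.1]{Jezequel2022} suggested, by analogy with least squares, that $d^2$ per round may be the limit for any regret-optimal method. Sketched versions of the online Newton step can run in linear time, but their regret bounds depend on the gradients being close to a low-dimensional subspace \cite{Luo2016}.

\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
Algorithm & Regret & Time per round \\
\midrule
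EG \cite{Helmbold1998} & $\beta \sqrt{T \log d}$ & $d$ \\
Soft-Bayes \cite{Orseau2017} & $\sqrt{d T \log d}$ & $d$ \\
Online Newton step \cite{Hazan2007} & $\beta d \log T$ & $d^2$ and a projection \\
PAE+DONS \cite{Mhammedi2022} & $d^2 \log^5 T$ & $d^3$ \\
BISONS \cite{Zimmert2022} & $d^2 \log^2 T$ & $\mathrm{poly}(d)$ \\
VB-FTRL \cite{Jezequel2022} & $d \log T$ & $d^2 T$ \\
Universal portfolio \cite{Cover1991,Kalai2002} & $d \log T$ & $d^4 T^{14}$ \\
Algorithm~\ref{alg_main} (randomized) & $d \log T$ & $d + d^3 / T$, amortized \\
\bottomrule
\end{tabular}
\caption{Online portfolio selection with $T \geq d$. Here $\beta$ is an assumed bound on the gradients. Constants, and logarithmic factors in the time, are omitted.}
\label{tab}
\end{table}

For quantum states, Q-Soft-Bayes has regret $\tilde{O}(\sqrt{dT})$ \cite{Lin2021}, and the matrix version of BISONS has regret $O(d^3 \log^2 T)$ \cite{Zimmert2022}. The matrix version of VB-FTRL has regret $O(d^2 \log T)$ and takes $T \, \mathrm{poly}(d)$ time per round \cite{Tseng2025}. Li and Tseng \cite{Li2026} showed that the exponent of $d$ in this regret cannot be lowered, and a matching $\Omega(d^2 \log T)$ bound is reported in \cite{Senge2026}.

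This paper makes the following contributions.
\begin{itemize}
\item We attain the optimal regret rate at nearly linear amortized cost, for all three decision sets. We know of no earlier algorithm that combines polylogarithmic worst-case regret with a cost per round subquadratic in $n$, even for bounded gradients.
\item We show that one randomly signed sum of gradients per phase retains enough curvature for logarithmic regret (Lemmas~\ref{lem_leverage} and~\ref{lem_signs}).
\end{itemize}

Several ingredients are borrowed. Signed sums of rows are the basis of CountSketch \cite{Charikar2002}, which Clarkson and Woodruff applied to offline least squares and robust regression \cite{Clarkson2013,Clarkson2015}. Leverage scores were estimated by random projections in \cite{Spielman2011}. Restarts financed by negative regret appear in \cite{Luo2018,Zimmert2022}, and our linearized barrier is related to the linear bias of \cite{Zimmert2022}. Lazy Hessian updates go back to Karmarkar \cite{Karmarkar1984}. The determinant argument is the one used for the online Newton step \cite{Hazan2007}, and subsampling of rounds is as in label efficient prediction \cite{CesaBianchi2005}.

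\subsection{Main Result}

We count operations on real numbers. A square root or a scalar random draw costs one operation, and a $d \times d$ eigendecomposition costs $O(d^3)$.

\begin{theorem} \label{thm_main}
Fix any sequence $A_1, \ldots, A_T$. With probability at least $1 - \delta$, Algorithm~\ref{alg_main} has the following properties.
\begin{enumerate}
\item Its regret is $O(nL)$.
\item It performs $O( n T L + n^3 L^6 )$ operations in total and stores $O( n^2 L^2 )$ numbers.
\end{enumerate}
The hidden constants are absolute.
\end{theorem}

\begin{remark}
For $T \geq d$ and $\delta = 1/T$, the regret is $O(d \log T)$ for portfolios and $O(d^2 \log T)$ for quantum states. The amortized cost per round is $\tilde{O}(n + n^3/T)$. It is subquadratic once $T \geq n^{1 + \Omega(1)}$, and nearly linear once $T \geq n^2$. In the latter regime, a quantum round costs $\tilde{O}(d^2)$, against $O(d^3)$ for one EG step.
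\end{remark}

Applying the theorem to random samples gives a method for maximum-likelihood quantum state tomography, the motivating problem of \cite{Li2017}.

\begin{corollary}
Let $f(\rho) := - K^{-1} \sum_{i=1}^K \log \tr ( M_i \rho )$, where $M_i \in \V$ are non-zero and positive semi-definite. For every $\varepsilon \in (0,1)$, one can compute $\hat{\rho} \in \D$ with $\E f(\hat{\rho}) - \min_{\D} f \leq \varepsilon$ in $\tilde{O}( n^2 / \varepsilon + n^3 )$ operations, regardless of $K$.
\end{corollary}

\begin{proof}
Draw the $A_t$ independently and uniformly from the $M_i$, and take $\delta = 1/T$. If the operation bound of Theorem~\ref{thm_main} is exceeded, announce $I/d$ from then on. The safeguards in Section~\ref{sec_proof} ensure that $\rho_t \in \D$ always.

Let $\tilde{\rho}_t := (1 - 1/T) \rho_t + I/(dT)$. The regret of these points is $O(nL)$ with probability $1 - 1/T$, and never exceeds $T \log (dT)$. Let $\hat{\rho}$ be their average. Since $\tilde{\rho}_t$ is independent of $A_t$ and $f$ is convex, $\E f(\hat{\rho}) - \min_{\D} f = O(nL/T)$. Take $T = \tilde{O}(n/\varepsilon)$.
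\end{proof}

For quantum states this is $\tilde{O}(d^4/\varepsilon + d^6)$, which improves on the bound $\tilde{O}(d^3/\varepsilon^2)$ of \cite{Tsai2024} when $\varepsilon \ll d^{-3/2}$.

Nearly linear time remains possible when the sequence reacts to the learner.

\begin{theorem} \label{thm_adaptive}
Let $A_t$ depend arbitrarily on rounds $1, \ldots, t-1$, including the learner's random choices in those rounds. With probability at least $1 - \delta$, a variant of Algorithm~\ref{alg_main} announces points of $\D$, has regret $O(nL)$, and performs $O( n T L^2 + n^4 L^6 )$ operations.
\end{theorem}

Theorem~\ref{thm_adaptive} is proved in Appendix~\ref{app_adaptive}.

\section*{Notation}

We write $\ip{A, B} := \tr (AB)$ on $\V$, and $\norm{\cdot}_p$ for the Schatten or vector $p$-norm. Inequalities between matrices or operators refer to the semi-definite order. Gradients are taken within $\V_0$. The symbol $\tilde{O}$ hides polylogarithmic factors. We set
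\[
\norm{v}_H := \ip{v, Hv}^{1/2} , \qquad \norm{B}_* := \max \{ \ip{B, v} \mid v \in \V_0, \ \norm{v}_H \leq 1 \} .
\]
Quantities belonging to a phase are measured with the operator $H$ of that phase.

For positive definite $A$ and $B$, let $\tau(A, B)$ be the vector of logarithms of the eigenvalues of $B^{-1} A$, in decreasing order, and let $D_p(A, B) := \norm{\tau(A,B)}_p$. The Gel'fand--Naimark theorem \cite[Section~III.4]{Bhatia1997} says that $\tau(A, C) - \tau(B, C)$ is majorized by $\tau(A, B)$. Hence
\begin{equation}
\norm{ \tau(A, C) - \tau(B, C) }_p \leq D_p(A, B) , \qquad 1 \leq p \leq \infty , \label{eq_gn}
\end{equation}
and in particular $D_p$ is a metric.

Finally, $\omega(r) := r - \log(1 + r)$, $\Delta := 1/50$, and $\lambda := (n+1)/d$. Thus $\lambda$ equals $1$, $(d+1)/2$, or $d$ for diagonal, symmetric, or Hermitian matrices, respectively.

\section{Proof of Theorem~\ref{thm_main}} \label{sec_proof}

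Announcing $I/d$ has regret at most $T \log d$, which settles the case $T \leq C_0 n$. We assume $T > C_0 n$, so that $M \leq T L^2$. Set
\[
L_1 := \log ( 4 d T M ) , \qquad \alpha := \frac{1}{8 + 4 L_1} , \qquad \Lambda := \log \frac{8T}{\delta} .
\]
Then $L_1$, $1/\alpha$, and $\Lambda$ are $O(L)$. Until $C_0$ is fixed in Section~\ref{sec_regret}, no hidden constant depends on it.

The algorithm includes two safeguards. When a sketch is drawn, the learner checks that
\begin{equation}
\frac{1}{k} \sum_{i=1}^k X_i^2 \leq 20 I , \qquad X_i := \rb^{-1/2} \xi_i \rb^{-1/2} . \label{eq_safe}
\end{equation}
Before calling \textsc{Update}, it checks that $\norm{G}_*, \norm{Y}_* \leq 2\theta$. If a check fails, it \emph{gives up} and announces $I/d$ in all remaining rounds.

Let $\rho^\star$ attain the maximum in \eqref{eq_regret}, and define
\[
u := \Big( 1 - \frac{1}{T} \Big) \rho^\star + \frac{I}{dT} , \qquad g_t := \log \frac{\ip{A_t, u}}{\ip{A_t, \rho_t}} .
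\]
The matrix $u$ is not random, and $\Reg_T \leq 2 + \sum_t g_t$. The analysis rests on the following proposition. The counter $N$ measures the work spent on the model, and the proposition says that this work lowers the regret.

\begin{proposition} \label{prop_epoch}
There is an absolute constant $c > 0$ such that, if $C_0$ is large enough, the following holds with probability at least $1 - \delta/2$. The learner never gives up, $\abs{g_t} \leq L_1$ for all $t$, and every epoch satisfies
\[
\sum_{t \ \mathrm{used}} ( g_t + \alpha g_t^2 ) \leq O(nL) - c N ,
\]
where $N$ is the counter at the end of the epoch.
\end{proposition}

We prove it in Sections~\ref{sec_model}--\ref{sec_epoch}, and then deduce the two statements of the theorem. Two technical arguments are deferred to Appendix~\ref{app_technical}.

Within an epoch, let $G_j$ and $Y_j$, $j = 1, \ldots, m$, be the final values of $G$ and $Y$ in its phases. For a used round, set $r_t := \ip{B_t, u} - 1$ and $x_t := \ip{B_t, \rho_t} - 1$, so that
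\[
g_t = \log ( 1 + r_t ) - \log ( 1 + x_t ) .
\]
Until Section~\ref{sec_regret}, sums over $t$ run over the used rounds of the epoch. Define
\[
Q_G := \sum_{j=1}^m \norm{G_j}_*^2 , \qquad Q_Y := \sum_{j=1}^m \norm{Y_j}_*^2 , \qquad W := \eta^2 \sum_t \norm{B_t}_*^2 .
\]

\subsection{The Model and Its Update} \label{sec_model}

Let $b(\rho) := - \log \det ( d \rho )$. Its tangent at a positive definite $\sigma$ is
\[
b_\sigma(\rho) := b(\sigma) - \tr ( \sigma^{-1} \rho ) + d \leq b(\rho) .
\]
The model consists of the center $\rb$, positive definite matrices $\sigma, \pi \in \V$, an affine function $\ell$, and, for each finished phase $j$, an affine function $y_j$ with linear part $Y_j$ and a weight $h_j \in (0, 1]$. These data define a convex function $F$ and the operator $H$:
\begin{align*}
F &:= \ell + \lambda b + \Delta \lambda \, b_\sigma + \frac{1}{2} \sum_j h_j y_j^2 , \\
\ip{v, Hv} &:= \lambda \tr ( \pi^{-1} v \pi^{-1} v ) + \sum_j h_j \ip{Y_j, v}^2 .
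\end{align*}
Initially $\rb = \sigma = \pi = I/d$, $\ell = 0$, and $m = 0$. Then $F(\rb) = 0$ and $\nabla F(\rb) = 0$.

Algorithm~\ref{alg_update} incorporates a phase and re-minimizes $F$. The matrix $\sigma$ is dragged behind the center, and $\pi$ is a lazily updated copy of $\sigma$. In lines 4 and 5, the eigenvectors of the stated products are kept. If $J$ halvings and $R$ resets have occurred so far in the epoch, the counter is
\[
N := m + J + \lambda R + \frac{\tr \sigma^{-1}}{dT} .
\]

\begin{algorithm}[t]
\caption{\textsc{Update}$(G, Y)$}
\label{alg_update}
\begin{algorithmic}[1]
\State $m \leftarrow m + 1$; \ $y_m \leftarrow \ip{Y, \cdot - \rb}$; \ $h_m \leftarrow 1$; \ $\ell \leftarrow \ell - \ip{G, \cdot - \rb}$
\While{$\norm{\nabla F(\rb)}_2 > \theta / T$}
\State $\rb \leftarrow \rb - H^{-1} \nabla F(\rb)$
\State change $\sigma$ by clipping the eigenvalues of $\rb^{1/2} \sigma^{-1} \rb^{1/2}$ to $[\eu^{-\Delta}, \eu^{\Delta}]$
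\State change $\pi$ by \emph{resetting} to $1$ each eigenvalue of $\sigma^{1/2} \pi^{-1} \sigma^{1/2}$ outside $[\eu^{-\Delta}, \eu^{\Delta}]$
\For{each $j$ with $h_j y_j(\rb)^2 \geq 1$} \Comment{a \emph{halving}}
\State $h_j \leftarrow h_j / 2$; \ then $\ell \leftarrow \ell + h_j \big( y_j(\rb) \, y_j - y_j(\rb)^2 / 2 \big)$
\EndFor
\EndWhile
\end{algorithmic}
\end{algorithm}

A halving replaces half of a quadratic term by its tangent at $\rb$, so it changes neither $F(\rb)$ nor $\nabla F(\rb)$. The update maintains the invariant
\begin{equation}
\rb > 0 , \quad D_\infty(\rb, \sigma) \leq \Delta , \quad D_\infty(\sigma, \pi) \leq \Delta , \quad h_j y_j(\rb)^2 < 1 \ \text{ for all } j . \label{eq_inv}
\end{equation}
Under \eqref{eq_inv}, every $v \in \V_0$ satisfies
\begin{equation}
\norm{v}_2 \leq \norm{ \rb^{-1/2} v \rb^{-1/2} }_2 \leq \eu^{2\Delta} \lambda^{-1/2} \norm{v}_H . \label{eq_dikin}
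\end{equation}
Hence $H \geq \Id / 2$. Since $B_t \geq 0$ and $\ip{B_t, \rb} = 1$, we also have $\abs{\ip{B_t, v}} \leq \norm{ \rb^{-1/2} v \rb^{-1/2} }_\infty$, and so $\norm{B_t}_* \leq 2$.

\begin{lemma} \label{lem_pass}
Suppose that \eqref{eq_inv} holds and $\nu := \norm{\nabla F(\rb)}_* \leq \Delta/2$. After one pass of the while loop, \eqref{eq_inv} holds again and the new value of $\nu$ is at most $\nu/2$. The center moves by at most $2\nu$ in $D_\infty$, and the change in $F(\rb)$ is at least
\[
\frac{\Delta^2 \lambda}{2} D_1 ( \sigma_{\mathrm{old}}, \sigma_{\mathrm{new}} ) - \nu^2 .
\]
\end{lemma}

The proof is in Appendix~\ref{app_technical}. By the second safeguard, the loop of the $j$-th update starts with $\nu \leq \norm{G_j}_* + 2\theta/T \leq \Delta/2$. By induction, \eqref{eq_inv} always holds between passes, and every loop terminates. Every phase starts with $N < M$, so during a phase
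\begin{equation}
\rb \geq \frac{I}{2dTM} , \qquad \norm{B_t}_2 \leq \tr B_t \leq 2dTM . \label{eq_floor}
\end{equation}

The next lemma bounds the linearized regret of the centers.

\begin{lemma} \label{lem_linear}
At the end of an epoch,
\[
\eta \sum_t r_t \leq 4 \sum_j \abs{y_j(u)} + 3 Q_G - \frac{J}{4} - \frac{\Delta^3}{2} \lambda R - \frac{\Delta}{2} \frac{\tr \sigma^{-1}}{dT} + O(nL) .
\]
\end{lemma}

\begin{proof}
We first bound $F(\rb)$ from below. The distance $D_1(\sigma, \pi)$ starts at zero. Line 4 raises it by at most $D_1(\sigma_{\mathrm{old}}, \sigma_{\mathrm{new}})$, and each reset lowers it by at least $\Delta$. The distances $D_1(\sigma_{\mathrm{old}}, \sigma_{\mathrm{new}})$ therefore sum to at least $\Delta R$. Line 1 does not change $F(\rb)$. Lemma~\ref{lem_pass} gives
\begin{equation}
F(\rb) \geq \frac{\Delta^3}{2} \lambda R - \frac{4}{3} \sum_j \Big( \norm{G_j}_* + \frac{2\theta}{T} \Big)^2 \geq \frac{\Delta^3}{2} \lambda R - 3 Q_G - 1 . \label{eq_value}
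\end{equation}

Next we evaluate at $u$ the tangent of $F$ at $\rb$. The functions subtracted from $\ell$ in line 1 sum to $\eta \sum_t r_t$ at $u$. By the stopping rule,
\begin{equation}
F(\rb) - 1 \leq F(\rb) + \ip{\nabla F(\rb), u - \rb} = - \eta \sum_t r_t + \lambda b_{\rb}(u) + \Delta \lambda b_\sigma(u) + \sum_j q_j , \label{eq_tangent}
\end{equation}
where $q_j$ collects the tangents coming from the $j$-th quadratic term. Explicitly, suppose that $h_j$ was halved $J_j$ times, at moments when $y_j(\rb)$ was $s_0, \ldots, s_{J_j - 1}$, and let $s$ be the final value of $y_j(\rb)$. Then
\[
q_j = \sum_{i < J_j} 2^{-i-1} \Big( s_i y_j(u) - \frac{s_i^2}{2} \Big) + 2^{-J_j} \Big( s y_j(u) - \frac{s^2}{2} \Big) .
\]
The halving rule and \eqref{eq_inv} give $1 \leq 2^{-i} s_i^2 < 2$ and $2^{-J_j} s^2 < 1$. The coefficient of $y_j(u)$ is thus at most $\sum_{i \geq 0} 2^{-(i+1)/2} + 1 < 4$ in absolute value, and
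\[
q_j \leq 4 \abs{y_j(u)} - J_j / 4 .
\]
Finally, $u \geq I/(dT)$ gives $b_{\rb}(u) \leq b(u) \leq d \log T$ and
\[
b_\sigma(u) = b_\sigma(u/2) - \frac{\tr ( \sigma^{-1} u )}{2} \leq d \log (2T) - \frac{\tr \sigma^{-1}}{2dT} .
\]
Insert these bounds and \eqref{eq_value} into \eqref{eq_tangent}, and use $\lambda d = n + 1$.
\end{proof}

The operator $H$ is not monotone in time, so the usual determinant argument does not bound $Q_Y$. It does apply to the terms that are never halved.

\begin{lemma} \label{lem_leverage}
At the end of an epoch, $Q_Y \leq 4 \theta^2 J + O(nL)$.
\end{lemma}

\begin{proof}
At most $J$ indices $j$ are ever halved, and each contributes at most $4\theta^2$. Let $\mathcal{S}$ be the set of the other indices. Identify $Y_j$ with its projection onto $\V_0$, and set $H_j := \Id/2 + \sum_{i \in \mathcal{S}, \, i < j} Y_i \otimes Y_i$. During phase $j$ we have $H \geq H_j$. Hence, for $j \in \mathcal{S}$,
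\[
\norm{Y_j}_*^2 \leq \min \{ 1, \ip{Y_j, H_j^{-1} Y_j} \} \leq 2 \log \big( 1 + \ip{Y_j, H_j^{-1} Y_j} \big) = 2 \log \frac{\det H_{j+1}}{\det H_j} .
\]
The sum over $\mathcal{S}$ is at most $2 n \log ( 1 + 2 \sum_j \norm{Y_j}_2^2 )$, which is $O(nL)$ by \eqref{eq_floor}.
\end{proof}

\subsection{One Signed Sum per Phase} \label{sec_signs}

The matrices $Y_j$ must be small enough at $u$ to be paid for by the curvature of the losses. They must also be large enough to account for $W$. The random signs give both properties. We use Markov's inequality in the following form: a non-negative supermartingale that starts at $1$ ends above $\eu^\Lambda$ with probability at most $\eu^{-\Lambda} = \delta/(8T)$.

\begin{lemma} \label{lem_signs}
For each epoch, outside an event of probability $2 \eu^{-\Lambda}$,
\begin{equation}
4 \sum_j \abs{y_j(u)} \leq \frac{\eta}{2} \sum_t \omega(r_t) + \frac{\eta m}{4} + \Lambda , \label{eq_dominate}
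\end{equation}
and, if $\norm{Y}_* \leq 1/2$ throughout the epoch,
\begin{equation}
W \leq 2^9 ( Q_Y + \Lambda ) . \label{eq_energy}
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_j$ be the running sum of $\epsilon_t r_t$ over the used rounds of phase $j$. At the end of the phase, $y_j(u) = \eta Z_j / 16$. A used round of phase $j$ multiplies the quantity
\[
\frac{\prod_i \cosh Z_i}{\prod_t \cosh r_t}
\]
by $1 + \epsilon_t \tanh (Z_j) \tanh (r_t)$, where $Z_j$ is the value before the round. Both $Z_j$ and $r_t$ are determined before $\epsilon_t$ is drawn, so this quantity is a non-negative martingale. Except with probability $\eu^{-\Lambda}$,
\[
\sum_j \log \cosh Z_j \leq \sum_t \log \cosh r_t + \Lambda .
\]
We have $\abs{z} \leq \log \cosh z + 1$. We also have $\log \cosh r \leq 2 \omega(r)$ for $r > -1$. Indeed, for $r \geq 0$ the derivatives satisfy $\tanh r \leq \min \{ r, 1 \} \leq 2r/(1+r)$, and for $r < 0$ we have $\log \cosh r \leq r^2/2 \leq \omega(r)$. This proves \eqref{eq_dominate}.

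Let $a_t$ be $\eta/8$ times the inner product of $Y$ and $B_t$ associated with $\norm{\cdot}_*$, where $Y$ is the value before round $t$. Expanding the squares gives
\[
Q_Y = 2^{-8} W + \sum_t \epsilon_t a_t .
\]
The process $\exp \sum_t ( - \epsilon_t a_t - a_t^2/2 )$ is a supermartingale. Except with probability $\eu^{-\Lambda}$, therefore, $\sum_t \epsilon_t a_t \geq - \sum_t a_t^2 / 2 - \Lambda$. If $\norm{Y}_* \leq 1/2$ throughout, then $\sum_t a_t^2 \leq 2^{-8} W$, and \eqref{eq_energy} follows.
\end{proof}

\subsection{Playing in a Random Subspace and Proof of Proposition~\ref{prop_epoch}} \label{sec_epoch}

The term $3 Q_G$ in Lemma~\ref{lem_linear} is the price of freezing the center during a phase. The learner recovers it by moving in the span of only $k$ random directions.

\begin{lemma} \label{lem_sketch}
If $C_0$ is large enough, then with probability at least $1 - \delta/4$ the learner never gives up and the following hold.
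\begin{enumerate}
\item[(i)] In every round, $\rb/2 \leq \rho_t \leq 3\rb/2$.
\item[(ii)] At all times, $\norm{G}_*, \norm{Y}_* \leq 2\theta$. Every phase ending before round $T$ has $\norm{G_j}_*^2 + \norm{Y_j}_*^2 \geq \theta^2/2$.
\item[(iii)] In every epoch, $\eta \sum_t ( x_t - 2 x_t^2 ) \geq 4 Q_G - 2^{16} W - \Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the start of a phase, and imagine that the phase continues until round $T$. Condition on the past and on all the coins and signs it would use. Since the sequence $(A_t)$ is fixed, this determines all the values that $B_t$, $G$, and $Y$ would take. There are at most $3T$ of them, and $S$ is independent of them. For each such matrix $B$, the variable $\norm{SB}_2^2$ is distributed as $\norm{B}_*^2 \chi_k^2 / k$. By the Chernoff bound,
\begin{equation}
\tfrac{1}{2} \norm{B}_*^2 \leq \norm{SB}_2^2 \leq 2 \norm{B}_*^2 \label{eq_jl}
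\end{equation}
holds for all of them, except with probability $6T \eu^{-k/16}$. By Lemma~\ref{lem_gauss} in the appendix, \eqref{eq_safe} fails with probability at most $d \eu^{7 - k/2}$. There are at most $T$ phases. For large $C_0$, both properties therefore hold in every phase with probability at least $1 - \delta/4$. Assume that they do.

When $\rho_t$ is announced, $\norm{SG}_2 < \theta$. By \eqref{eq_safe} and the Cauchy--Schwarz inequality,
\[
\norm{ \rb^{-1/2} ( \rho_t - \rb ) \rb^{-1/2} }_\infty \leq 16 \sqrt{20} \, \theta \leq 1/2 .
\]
This proves (i). It uses only \eqref{eq_safe}, so the safeguarded learner always announces points of $\D$.

Before each round, \eqref{eq_jl} gives $\norm{G}_*, \norm{Y}_* \leq \sqrt{2} \, \theta$, and the round adds at most $2\eta$ to each. The lower bound in (ii) follows from \eqref{eq_jl} and the rule for ending a phase. In particular, neither safeguard is triggered.

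For (iii), observe that $x_t = 16 \ip{S B_t, S G}$, where $G$ is the value before round $t$. Summing over the used rounds of phase $j$,
\[
\eta \sum x_t = 8 \norm{S G_j}_2^2 - 8 \eta^2 \sum \norm{S B_t}_2^2 \geq 4 \norm{G_j}_*^2 - 16 \eta^2 \sum \norm{B_t}_*^2 .
\]
Moreover, $x_t^2 \leq 2^9 \theta^2 \norm{B_t}_*^2 = 2^9 \eta \norm{B_t}_*^2$. Summing over the phases gives $\eta \sum_t (x_t - 2x_t^2) \geq 4 Q_G - 1040 W$, which implies (iii).
\end{proof}

The slack in (iii) is there for Appendix~\ref{app_adaptive}.

\begin{proof}[Proof of Proposition~\ref{prop_epoch}]
There are at most $T$ epochs. With probability at least $1 - \delta/2$, the conclusions of Lemmas~\ref{lem_signs} and~\ref{lem_sketch} hold for all of them. By (i) and \eqref{eq_floor}, the matrices $u$, $\rb$, and $\rho_t$ lie between $\eu^{-L_1} I$ and $I$. Hence $\abs{g_t} \leq L_1$ and $\abs{\log(1 + r_t)} \leq L_1$. Property (i) also gives $\abs{x_t} \leq 1/2$.

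For real $w$ we have $\eu^w - 1 - w \geq w^2 / (2 + \abs{w})$; for $w < 0$ this is the inequality $\eu^{w} \geq (2 + w)/(2 - w)$. Taking $w = \log(1 + r_t)$,
\[
g_t^2 \leq 2 \log^2 ( 1 + r_t ) + 8 x_t^2 \leq ( 4 + 2 L_1 ) \omega(r_t) + 8 x_t^2 .
\]
Thus $\alpha g_t^2 \leq \omega(r_t)/2 + x_t^2$. Since $\log(1 + x) \geq x - x^2$ for $\abs{x} \leq 1/2$,
\[
\eta \sum_t ( g_t + \alpha g_t^2 ) \leq \eta \sum_t r_t - \frac{\eta}{2} \sum_t \omega(r_t) - \eta \sum_t ( x_t - 2 x_t^2 ) .
\]
Apply Lemma~\ref{lem_linear}, \eqref{eq_dominate}, (iii), and \eqref{eq_energy}. The terms $\omega(r_t)$ cancel, and the right-hand side is at most
\[
\frac{\eta m}{4} - Q_G + 2^{25} Q_Y - \frac{J}{4} - \frac{\Delta^3}{2} \lambda R - \frac{\Delta}{2} \frac{\tr \sigma^{-1}}{dT} + O(nL) .
\]
By (ii), $- Q_G \leq Q_Y - \eta (m-1)/2$. By Lemma~\ref{lem_leverage}, $2^{26} Q_Y \leq J/16 + O(nL)$. Therefore
\[
\eta \sum_t ( g_t + \alpha g_t^2 ) \leq O(nL) - \frac{\eta m}{4} - \frac{J}{8} - \frac{\Delta^3}{2} \lambda R - \frac{\Delta}{2} \frac{\tr \sigma^{-1}}{dT} .
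\]
Dividing by $\eta$ proves the proposition with $c = 1/4$.
\end{proof}

\subsection{Proof of Statement 1} \label{sec_regret}

We pass from the used rounds to all rounds. Consider epoch $e$, and let $p := 2^{-e}$. Let $\chi_t$ be the indicator that round $t$ is used. The number $z_t := \alpha g_t$ is determined before the coin of round $t$ is tossed. If $\abs{z_t} \leq 1/2$, then $\eu^{-z_t - z_t^2} \leq 1 - z_t$, and averaging over the coin gives
\[
\E \exp \big( p z_t - \chi_t ( z_t + z_t^2 ) \big) \leq \eu^{p z_t} ( 1 - p z_t ) \leq 1 .
\]
The product of these exponentials over the rounds of the epoch with $\abs{z_t} \leq 1/2$ is thus a supermartingale. On the event of Proposition~\ref{prop_epoch}, all rounds satisfy this restriction. After discarding a further event of probability $\delta/8$, every epoch satisfies
\begin{equation}
2^{-e} \sum_{t \in \text{epoch } e} g_t \leq \sum_{t \ \mathrm{used}} ( g_t + \alpha g_t^2 ) + \frac{\Lambda}{\alpha} \leq C_1 n L^2 - cN , \label{eq_sampled}
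\end{equation}
where $C_1 \geq 1$ is an absolute constant independent of $C_0$.

Fix $C_0 \geq 3 C_1 / c$, large enough for Proposition~\ref{prop_epoch}. Every epoch other than the last ends with $N \geq M$, so it satisfies
\begin{equation}
\sum_{t \in \text{epoch } e} g_t \leq - 2^{e+1} C_1 n L^2 . \label{eq_negative}
\end{equation}
If the last epoch has index $e \geq 1$, it contributes at most $2^e C_1 n L^2$. Epoch $e - 1$ cancels this amount, and so $\sum_{t=1}^T g_t \leq 0$. If there is only one epoch, all rounds are used, and Proposition~\ref{prop_epoch} gives $\sum_{t=1}^T g_t \leq O(nL)$. This proves Statement 1.

\subsection{Proof of Statement 2}

We work on the same event. Since $\abs{g_t} \leq L_1$, inequality \eqref{eq_negative} forces $2^{e+1} \leq T L_1$. There are therefore $O(L)$ epochs, each with $O(M)$ phases. Apart from the work done between phases, a round costs $O(nk) = O(nL)$. It remains to count that work in one epoch.

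We maintain a Cholesky factorization of $H$ in a fixed orthonormal basis of $\V_0$. A rank-one modification of it costs $O(n^2)$ \cite{Gill1974}. A product or an eigendecomposition of elements of $\V$ also costs $O(n^2)$.

\begin{itemize}
\item \emph{Sketches.} Drawing $S$ and checking the safeguards costs $O(n^2 k)$ per phase.

\item \emph{Passes.} During one update, the center moves by at most $2\Delta$ in $D_\infty$, by Lemma~\ref{lem_pass}. By \eqref{eq_inv} and \eqref{eq_floor}, $H \leq \eu^{O(L)} \Id$ throughout, and so $\norm{\nabla F(\rb)}_2 \leq \eu^{O(L)} \nu$. As $\nu$ is halved in each pass, an update has $O(L)$ passes. Each costs $O(n^2 + nm) = O(nM)$, excluding changes to the factorization.

\item \emph{Changes to the factorization.} A new term or a halving is one rank-one modification. A reset replaces $\pi^{-1}$ by $\pi_+^{-1} = \pi^{-1} \pm z z^{\mathrm{H}}$ for a vector $z$. It changes $\tr ( \pi^{-1} v \pi^{-1} v )$ by
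\[
\pm \norm{ ( \pi^{-1} + \pi_+^{-1} )^{1/2} v z }_2^2 .
\]
Up to sign, this is a sum of at most $2d$ squares of real linear forms in $v$. In the diagonal case, $z$ lies on a coordinate axis and there is one square. A reset therefore amounts to $O(\lambda)$ rank-one modifications, and the epoch needs $O(m + J + \lambda R)$ of them. The sum $m + J + \lambda R$ is below $M$ before the last update, and each pass of that update adds at most $m + \lambda d = O(M)$. The total is $O(ML)$ modifications.
\end{itemize}

An epoch thus costs $O(n M^2 L) = O(n^3 L^5)$ between phases, and the whole run costs $O(nTL + n^3 L^6)$. The memory is dominated by the $O(M)$ matrices $Y_j$. This proves Statement 2.

\section{Concluding Remarks}

We have shown that, for $T \geq n^2$, a randomized learner can have both the optimal regret rate for the logarithmic loss and a running time nearly linear in the input.

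\subsection{The Role of Negative Regret}

Every expensive operation is charged to a negative term in the regret. A halving is paid for by the gap between a tangent and $4 \abs{y_j(u)}$. A reset is paid for by the increase of the linearized barrier when $\sigma$ is dragged. A phase ended by a large $G$ is paid for by the moves in the random subspace. Lemma~\ref{lem_leverage} controls the remaining phases.

An epoch that has consumed $\tilde{O}(n^3)$ operations has therefore put the learner ahead of the comparator. The learner spends this lead by halving the fraction of rounds it uses. The next complete epoch then earns twice as much, which is why there are only $O(L)$ epochs.

\subsection{Limitations and Open Questions}

The constants were chosen to keep the proof short and are far too large for practical use. The time bounds are amortized, since a round that ends a phase can cost $\tilde{O}(n^3)$. They also assume exact real arithmetic.

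Randomization is essential to our argument. Even in Theorem~\ref{thm_adaptive}, the matrix $A_t$ may not depend on the random choices of round $t$, whereas the deterministic algorithms in Table~\ref{tab} need no such restriction. We do not know whether a deterministic learner can have logarithmic regret in subquadratic time per round. Nor do we know whether the term $n^3$ can be removed.

\appendix

\section{Technical Lemmas for Section~\ref{sec_proof}} \label{app_technical}

\begin{proof}[Proof of Lemma~\ref{lem_pass}]
Norms refer to the operator $H$ at the start of the pass, and a subscript $+$ marks new values. We use repeatedly that $\tr ( P v P v )$ is monotone in $P \geq 0$.

\emph{Line 3.} Let $v := - H^{-1} \nabla F(\rb)$, so $\norm{v}_H = \nu$. By \eqref{eq_dikin}, for $s \in [0,1]$ the matrix $\rb + s v$ is positive definite and
\[
D_2 ( \rb + s v, \rb ) \leq 2 \nu \lambda^{-1/2} \leq \Delta .
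\]
Hence $D_\infty ( \rb + s v, \pi ) \leq 3\Delta$. The Hessian of $F$ on this segment then lies between $\eu^{-6\Delta} H$ and $\eu^{6\Delta} H$. As $\nabla F(\rb) = - Hv$,
\[
\norm{ \nabla F(\rb_+) }_* = \Big\Vert \int_0^1 \big( \nabla^2 F ( \rb + s v ) - H \big) v \, \mathrm{d} s \Big\Vert_* \leq ( \eu^{6\Delta} - 1 ) \nu \leq 0.13 \, \nu .
\]
Convexity gives $F(\rb_+) \geq F(\rb) - \nu^2$.

\emph{Line 4.} Let $\tau := \tau ( \rb_+, \sigma )$, and let $\tau'$ be its projection onto the cube $[-\Delta, \Delta]^d$. The vector $\tau(\rb, \sigma)$ lies in this cube, so \eqref{eq_gn} gives
\[
\norm{ \tau - \tau' }_2 \leq 2 \nu \lambda^{-1/2} \leq \Delta .
\]
By construction, $D_p(\sigma, \sigma_+) = \norm{\tau - \tau'}_p$. For $w \in \V_0$, the change in $\ip{\nabla F(\rb_+), w}$ has absolute value
\begin{align*}
\Delta \lambda \, \abs{ \tr ( ( \sigma^{-1} - \sigma_+^{-1} ) w ) }
&\leq \Delta \lambda \, \eu^{2\Delta} \norm{\tau - \tau'}_2 \, \norm{ \rb_+^{-1/2} w \rb_+^{-1/2} }_2 \\
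&\leq 2 \Delta \eu^{5\Delta} \nu \norm{w}_H \leq 0.05 \, \nu \norm{w}_H .
\end{align*}
With $\phi(s) := \eu^s - 1 - s$, we have $b_\sigma(\rb_+) = b(\rb_+) - \sum_i \phi(\tau_i)$, and likewise for $\sigma_+$ and $\tau'$. Clipping moves each $\tau_i$ toward zero, and $\abs{\phi'(s)} \geq \Delta/2$ for $\abs{s} \geq \Delta$. Thus $F(\rb_+)$ increases by at least $( \Delta^2 \lambda / 2 ) \norm{\tau - \tau'}_1$.

\emph{Lines 5--7.} These lines change neither $F(\rb_+)$ nor $\nabla F(\rb_+)$. We have $D_\infty(\sigma_+, \pi) \leq 2\Delta$, so the resets give $D_\infty(\pi, \pi_+) \leq 2\Delta$. Also, $h_j^{1/2} \abs{y_j(\rb_+)} < 1 + \nu < \sqrt{2}$, so one halving restores the last condition of \eqref{eq_inv}. The two conditions on distances hold by construction. Finally, $H_+ \geq H/2$, so the new value of $\nu$ is at most $0.18 \sqrt{2} \, \nu \leq \nu/2$.
\end{proof}

\begin{lemma} \label{lem_gauss}
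Suppose that \eqref{eq_inv} holds. Let $\xi_1, \ldots, \xi_q \sim \mathcal{N}(0, H^{-1})$ be independent, and let $X_i := \rb^{-1/2} \xi_i \rb^{-1/2}$. If $s > 0$ and $q s^2 \geq 14$, then
\[
\frac{1}{q} \sum_{i=1}^q X_i^2 \leq 5 ( 1 + s )^2 I
\]
except with probability $d \eu^{7 - q s^2/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq_dikin}, $X_i$ is the image of a standard Gaussian vector under a linear map into $\V$ of norm at most $\eu^{2\Delta} \lambda^{-1/2}$. In each of the three cases, the squares of the standard orthonormal basis of $\V$ sum to $\lambda I$. Hence $\E \norm{X_i z}_2^2 \leq \eu^{4\Delta}$ for every unit vector $z$.

The variable $\varphi(z) := ( q^{-1} \sum_i \norm{X_i z}_2^2 )^{1/2}$ therefore has mean at most $\eu^{2\Delta}$. It is an $\eu^{2\Delta} (\lambda q)^{-1/2}$-Lipschitz function of the underlying standard Gaussian vector. Gaussian concentration \cite{Boucheron2013} gives $\varphi(z) \leq \eu^{2\Delta} (1 + s)$, except with probability $\eu^{-\lambda q s^2/2}$.

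In the diagonal case, it suffices to check the $d$ coordinate vectors. Otherwise, take a $(1/2)$-net of the unit sphere with at most $5^{2d} \leq \eu^{7\lambda}$ points. Since $\varphi$ is a seminorm, its maximum on the sphere is at most twice its maximum on the net. A union bound and $4 \eu^{4\Delta} \leq 5$ finish the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm_adaptive}} \label{app_adaptive}

Section~\ref{sec_proof} used that the sequence is fixed in two places: in Lemma~\ref{lem_sketch}, and in treating $u$ as non-random. We replace both arguments. The model, the epochs, and the second safeguard are unchanged. Below, $C$ denotes large absolute constants, and $\zeta$ is a standard normal variable.

\emph{The modified phase.} At the start of a phase, draw a pool of $P := \lceil C n L \rceil$ independent vectors $\xi_i \sim \mathcal{N}(0, H^{-1})$. With probability at least $1 - \delta/(8T)$, it has the following properties.
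\begin{enumerate}
\item[(a)] For all $B \in \V$, $P^{-1} \sum_i \ip{B, \xi_i}^2 \leq 2 \norm{B}_*^2$.
\item[(b)] For all $B$ with $\norm{B}_* > 0$ and all $s > 0$, the fraction of indices with $\abs{\ip{B, \xi_i}} \leq s \norm{B}_*$ is within $0.01$ of $\mathsf{P} ( \abs{\zeta} \leq s )$.
\item[(c)] $P^{-1} \sum_i X_i^2 \leq 20 I$, and $\norm{X_i}_\infty^2 = O(L)$ for every $i$.
\end{enumerate}
Property (a) holds because a $P \times n$ standard Gaussian matrix has norm at most $\sqrt{P} + \sqrt{n} + s$, except with probability $\eu^{-s^2/2}$. Property (b) is the Vapnik--Chervonenkis inequality for half-spaces: with probability $1 - \delta'$, their empirical measures are uniformly accurate to $O( \sqrt{ ( n + \log(1/\delta') ) / P } )$. See \cite{Boucheron2013,Vershynin2018} for these facts. Property (c) is Lemma~\ref{lem_gauss} with $q = P$ and with $q = 1$.

Let $\psi$ be the function with $\psi(0) = 0$ whose derivative $\psi'(s)$ is $s$ clipped to $[-\theta, \theta]$. In each round, draw a list $\mathcal{I}$ of $k' := \lceil C L^2 \rceil$ independent uniform indices, and announce
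\[
\rho_t := \rb + \frac{64}{k'} \sum_{i \in \mathcal{I}} \psi' ( \ip{G, \xi_i} ) \, \xi_i .
\]
After updating $G$ and $Y$, draw a fresh list of the same length. In the test that ends the phase, replace $\norm{SG}_2$ by the median of $\abs{\ip{G, \xi_i}}$ over this list, divided by the median of $\abs{\zeta}$. Do the same for $Y$. This is the median estimator of \cite{Indyk2006}.

\emph{Properties (i)--(iii) of Lemma~\ref{lem_sketch}.} The matrix Chernoff inequality \cite{Tropp2012} concerns the average of $k'$ independent copies of a random $d \times d$ matrix $Z$ with $0 \leq Z \leq \kappa I$ and $\E Z \leq \mu I$. It says that this average is at most $2 \mu I$, except with probability $d \eu^{- k' \mu / (3\kappa)}$. Together with (c), it gives $(k')^{-1} \sum_{i \in \mathcal{I}} X_i^2 \leq 40 I$ in all rounds, except with probability $\delta/16$. Since $64 \sqrt{40} \, \theta \leq 1/2$, property (i) follows as before.

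By (b) and Hoeffding's inequality, a median estimate is within a factor $\sqrt{2}$ of the true norm, except with probability $2 \eu^{-k'/50}$. All the estimates are thus this accurate, except with probability $\delta/16$. Property (ii) follows as before.

For (iii), let $\Psi(G) := 64 P^{-1} \sum_{i=1}^P \psi ( \ip{G, \xi_i} )$. Write $\mathsf{E}_t$ for expectation over the list $\mathcal{I}$ of round $t$, which is independent of $A_t$ and of the coin. The function $\psi'$ is $1$-Lipschitz and bounded by $\theta$. By (a) and Jensen's inequality,
\[
\Psi ( G + \eta B_t ) \leq \Psi(G) + \eta \, \mathsf{E}_t x_t + 64 \eta^2 \norm{B_t}_*^2 , \qquad \mathsf{E}_t x_t^2 \leq 2^{13} \eta \norm{B_t}_*^2 .
\]
By (b), at least half of the indices satisfy $\abs{\ip{G, \xi_i}} \geq \norm{G}_*/2$. Hence $\Psi(G) \geq 4 \norm{G}_*^2$ whenever $\norm{G}_* \leq 2\theta$. Summing over the used rounds of an epoch,
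\begin{equation}
\eta \sum_t ( \mathsf{E}_t x_t - 4 \, \mathsf{E}_t x_t^2 ) \geq 4 Q_G - 2^{16} W . \label{eq_mean}
\end{equation}
For all real $x$,
\[
\eu^{- \eta x + 2 \eta x^2} \mathbf{1}_{\{ \abs{x} \leq 1/2 \}} \leq 1 - \eta x + 4 \eta x^2 .
\]
It follows that the product over the used rounds of
\[
\exp \big( - \eta x_t + 2 \eta x_t^2 + \eta \, \mathsf{E}_t x_t - 4 \eta \, \mathsf{E}_t x_t^2 \big) \mathbf{1}_{\{ \abs{x_t} \leq 1/2 \}}
\]
is a supermartingale. Under (i), all the indicators equal one. Markov's inequality and \eqref{eq_mean} give (iii) for all epochs, except with probability $\delta/8$. Inequality \eqref{eq_energy} does not involve $u$, and its proof is unchanged. It accounts for a further failure probability $\delta/8$.

\emph{The comparator.} For $w \in \D$, let $u_w := (1 - 1/T) w + I/(dT)$. For each fixed $w$, the processes used to prove \eqref{eq_dominate} and \eqref{eq_sampled} with $u = u_w$ remain supermartingales, because the sign and the coin of round $t$ are drawn after $A_t$. Let $\Gamma(w)$ be the sum of their final values over all epochs. Then $\E \Gamma(w) \leq 2T$. By Fubini's theorem and Markov's inequality, the average of $\Gamma$ over $\D$ is at most $8T/\delta$, except with probability $\delta/4$.

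The set $(1 - 1/T) \rho^\star + T^{-1} \D$ occupies a fraction $T^{-n}$ of the volume of $\D$. It therefore contains a point $w$ with $\log \Gamma(w) \leq \Lambda + n \log T$. Take $u := u_w$. Then $u \geq I/(dT)$ and $u \geq (1 - 1/T)^2 \rho^\star$, so $\Reg_T \leq 4 + \sum_t g_t$. Inequalities \eqref{eq_dominate} and \eqref{eq_sampled} hold with $\Lambda$ replaced by $\Lambda + n \log T$. This adds $O(nL)$ to the bound of Proposition~\ref{prop_epoch} and $O(nL^2)$ to \eqref{eq_sampled}, which affects only the constants. The failure probabilities sum to less than $\delta$, and the regret is $O(nL)$ as in Section~\ref{sec_regret}.

\emph{Running time.} A round costs $O(nk') = O(nL^2)$. There are $O(ML)$ phases in total, and each pool costs $O(n^2 P)$, which gives $O(n^4 L^4)$. The updates cost $O(n^3 L^6)$ as before. \qed

\begin{thebibliography}{99}

\bibitem{Bhatia1997} R. Bhatia. \emph{Matrix Analysis}. Springer, 1997.

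\bibitem{Boucheron2013} S. Boucheron, G. Lugosi, and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.

\bibitem{CesaBianchi2005} N. Cesa-Bianchi, G. Lugosi, and G. Stoltz. Minimizing regret with label efficient prediction. \emph{IEEE Trans. Inf. Theory} 51, 2005.

\bibitem{Charikar2002} M. Charikar, K. Chen, and M. Farach-Colton. Finding frequent items in data streams. \emph{ICALP}, 2002.

\bibitem{Clarkson2013} K. L. Clarkson and D. P. Woodruff. Low rank approximation and regression in input sparsity time. \emph{STOC}, 2013.

\bibitem{Clarkson2015} K. L. Clarkson and D. P. Woodruff. Sketching for M-estimators: A unified approach to robust regression. \emph{SODA}, 2015.

\bibitem{Cover1991} T. M. Cover. Universal portfolios. \emph{Math. Finance} 1, 1991.

\bibitem{Erven2020} T. van Erven, D. van der Hoeven, W. Kot{\l}owski, and W. M. Koolen. Open problem: Fast and optimal online portfolio selection. \emph{COLT}, 2020.

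\bibitem{Gill1974} P. E. Gill, G. H. Golub, W. Murray, and M. A. Saunders. Methods for modifying matrix factorizations. \emph{Math. Comp.} 28, 1974.

\bibitem{Hazan2007} E. Hazan, A. Agarwal, and S. Kale. Logarithmic regret algorithms for online convex optimization. \emph{Mach. Learn.} 69, 2007.

\bibitem{Helmbold1998} D. P. Helmbold, R. E. Schapire, Y. Singer, and M. K. Warmuth. On-line portfolio selection using multiplicative updates. \emph{Math. Finance} 8, 1998.

\bibitem{Indyk2006} P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{J. ACM} 53, 2006.

\bibitem{Jezequel2022} R. J\'ez\'equel, D. M. Ostrovskii, and P. Gaillard. Efficient and near-optimal online portfolio selection. arXiv:2209.13932.

\bibitem{Kalai2002} A. Kalai and S. Vempala. Efficient algorithms for universal portfolios. \emph{J. Mach. Learn. Res.} 3, 2002.

\bibitem{Karmarkar1984} N. Karmarkar. A new polynomial-time algorithm for linear programming. \emph{Combinatorica} 4, 1984.

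\bibitem{Li2017} Y.-H. Li and V. Cevher. Convergence of the exponentiated gradient method with Armijo line search. arXiv:1712.08480.

\bibitem{Li2026} Y.-H. Li and W.-F. Tseng. Regret lower bound for online learning of quantum states with logarithmic loss, with applications to quantum state tomography and confidence sequences for matrix means. arXiv:2610.21273.

\bibitem{Lin2021} C.-M. Lin, Y.-M. Hsu, and Y.-H. Li. Maximum-likelihood quantum state tomography by Soft-Bayes. arXiv:2012.15498.

\bibitem{Luo2016} H. Luo, A. Agarwal, N. Cesa-Bianchi, and J. Langford. Efficient second order online learning by sketching. \emph{NeurIPS}, 2016.

\bibitem{Luo2018} H. Luo, C.-Y. Wei, and K. Zheng. Efficient online portfolio with logarithmic regret. \emph{NeurIPS}, 2018.

\bibitem{Mhammedi2022} Z. Mhammedi and A. Rakhlin. Damped online Newton step for portfolio selection. \emph{COLT}, 2022.

\bibitem{Ordentlich1998} E. Ordentlich and T. M. Cover. The cost of achieving the best portfolio in hindsight. \emph{Math. Oper. Res.} 23, 1998.

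\bibitem{Orseau2017} L. Orseau, T. Lattimore, and S. Legg. Soft-Bayes: Prod for mixtures of experts with log-loss. \emph{ALT}, 2017.

\bibitem{Senge2026} S. Senge. LAIF: Autoresearch for the rest of us. arXiv:2612.01141, Section 10.30.21.

\bibitem{Spielman2011} D. A. Spielman and N. Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.} 40, 2011.

\bibitem{Tropp2012} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.

\bibitem{Tsai2024} C.-E. Tsai, H.-C. Cheng, and Y.-H. Li. Fast minimization of expected logarithmic loss via stochastic dual averaging. \emph{AISTATS}, 2024.

\bibitem{Tseng2025} W.-F. Tseng, K.-C. Chen, Z.-H. Xiao, and Y.-H. Li. Online learning of quantum states with logarithmic loss via VB-FTRL. \emph{ALT}, 2025.

\bibitem{Vershynin2018} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

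\bibitem{Zimmert2022} J. Zimmert, N. Agarwal, and S. Kale. Pushing the efficiency-regret Pareto frontier for online learning of portfolios and quantum states. \emph{COLT}, 2022.

\end{thebibliography}

\end{document}
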